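\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\hG}{\widehat G}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hT}{\widehat{\mathfrak t}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sM}{\mathsf M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fS}{\mathfrak S}
\def\Hom{{\rm Hom}}
\def\Ad{{\rm Ad}}
\def\Aut{{\rm Aut}}
\def\Sw{{\rm Sw}}
\def\Bun{{\rm Bun}}
\def\Hk{{\rm Hk}}
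\def\Pf{{\rm Pf}}
\def\pr{{\rm pr}}
\def\ind{{\rm ind}}

\title[Formal degrees and adjoint conductors]{Formal degrees and adjoint conductors over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split simple adjoint group over a local field of characteristic $p>0$, with no condition on $p$. We study the formal degree conjecture for inertially discrete Genestier--Lafforgue parameters. For a representation induced from a character sheaf with bounded intertwining, we show that the formal degree is exactly $|\gamma(0,\Ad\circ\varphi)|$. We also show that the adjoint inertial type of every representation with inertially discrete parameter comes, after unramified base change, from a character sheaf, and from a generic supercuspidal representation which satisfies the conjectured upper bound on the formal degree up to a constant. The proof is global. It uses a volume form, built from Hecke functors, in the cohomology of the moduli of $G$-bundles on the projective line.
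\end{abstract}

\maketitle

\section{\bf Statement of Results}

This paper compares the formal degree of a supercuspidal representation over a local function field with the adjoint conductor of its Langlands parameter.

Let $F=\F_q((t))$ and $F_n=\F_{q^n}((t))$, with common inertia group $I_F$, and let $p$ be the characteristic. Let $G$ be a split simple adjoint group over $\F_q$, with dual group $\hG$ and $\hg={\rm Lie}(\hG)$. We give the first congruence subgroup of $G(F_n)$ the volume $q^{-n\dim G}$. Genestier and V.~Lafforgue \cite{GeL} attach a semisimple parameter $\varphi_\pi$ to each irreducible representation $\pi$. A parameter $\varphi$ is {\it inertially discrete} if $\hg^{\varphi(I_F)}=0$. In that case
\[ |\gamma(0,\Ad\circ\varphi)|=q^{a(\varphi)/2},\qquad a(\varphi)=\dim G+\Sw(\Ad\circ\varphi), \]
for an additive character of level $0$. Hiraga, Ichino and Ikeda \cite{HII} conjecture that the formal degree $d(\pi)$ is this number times a rational factor which comes from the centralizer of $\varphi$.

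Let $I\subset L^+G$ be the standard Iwahori subgroup of the positive loop group, $I^+$ its pro-unipotent radical and $L^mG$ the $m$-th congruence subgroup. A {\it geometric character} is a pair $(K,\chi)$, where $K$ is a closed connected subgroup with $L^mG\subset K\subset I^+$ for some $m$, and $\chi$ is a multiplicative local system of rank one on $K/L^mG$. It gives characters $\chi_n$ of the groups $K_n=K(\F_{q^n})$. We set
\[ \Pi_n=\ind_{K_n}^{G(F_n)}\chi_n,\qquad b=\dim L^+G/K . \]
If $\Pi_n$ is supercuspidal, it has finite length, and the formal degrees of its constituents add up to $d(\Pi_n)=q^{nb}$.

\begin{thm}\label{T:main}
Let $p$ be arbitrary, and consider the following data:
\begin{itemize}
\item a geometric character $(K,\chi)$ over $\F_q$;
\item a constant $c>0$ such that, for all $n$, each irreducible quotient of $\Pi_n$ is supercuspidal of formal degree at least $c\,q^{nb}$;
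\item a constituent $\pi$ of $\Pi_1$ such that $\varphi_\pi$ is inertially discrete.
\end{itemize}
Then:
\begin{itemize}
\item[(i)] $\Ad\circ\varphi_{\pi'}|_{I_F}\cong\Ad\circ\varphi_\pi|_{I_F}$ for every constituent $\pi'$ of every $\Pi_n$;
\item[(ii)] $a(\varphi_\pi)=2b$, that is,
\[ d(\Pi_1)=|\gamma(0,\Ad\circ\varphi_\pi)|; \]
\item[(iii)] $\Pi_n$ has a generic constituent for all sufficiently divisible $n$.
\end{itemize}
\end{thm}

The second hypothesis is usually checked by computing intertwining. Mackey theory gives the following special case.

\begin{cor}\label{C:main}
Suppose that the elements of $G(F_n)$ which intertwine $\chi_n$ form a group $J_n$, and that $[J_n:K_n]$ is bounded in $n$. Let $\pi=\ind_{J_1}^{G(F)}\rho$, where $\rho$ is irreducible and contains $\chi_1$. If $\varphi_\pi$ is inertially discrete, then
\[ d(\pi)=\frac{\dim\rho}{[J_1:K_1]}\cdot|\gamma(0,\Ad\circ\varphi_\pi)|. \]
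\end{cor}

The next theorem assumes nothing about how $\pi$ is constructed.

\begin{thm}\label{T:main2}
Let $p$ be arbitrary, and let $\pi$ be any irreducible representation of $G(F)$ such that $\varphi_\pi$ is inertially discrete. Then there are an integer $n_0$, a geometric character $(K,\chi)$ over $\F_{q^{n_0}}$ and a constant $C$ such that, for every multiple $n$ of $n_0$:
\begin{itemize}
\item[(i)] every irreducible quotient $\pi'$ of $\Pi_n$ has $\Ad\circ\varphi_{\pi'}|_{I_F}\cong\Ad\circ\varphi_\pi|_{I_F}$;
\item[(ii)] one of these quotients, say $\pi_n$, is generic and satisfies
\[ d(\pi_n)\le C\cdot|\gamma(0,\Ad\circ\varphi_{\pi_n})|. \]
\end{itemize}
\end{thm}

These results fall short of the full conjecture in three ways.
\begin{itemize}
\item[-] We do not identify the factor $\dim\rho/[J_1:K_1]$ with the one predicted in \cite{HII}. That is a question about the internal structure of L-packets.
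\item[-] Theorem \ref{T:main2} gives only an upper bound for $d(\pi_n)$. We do not prove that its geometric character can be chosen to satisfy the second hypothesis of Theorem \ref{T:main}.
\item[-] Discrete parameters which are not inertially discrete are not treated.
\end{itemize}

Let us recall the earlier work. Gan and Lomel\'i \cite{GaL} globalized supercuspidal representations and used \cite{La} to express the Plancherel measure of a parabolic induction by Galois gamma factors. This accounts for the part of $\hg$ outside the Levi subalgebra. The formal degree is the remaining factor of the Plancherel formula, and no functional equation of Eisenstein series sees it. The conjecture has been established for ${\rm GL}_n$ in \cite{HII}, and it is treated for $p$-adic classical groups and $G_2$ in \cite{BP,Ta}; see \cite{Kr} for function fields. Schwein \cite{Sch} and Ohara \cite{Oh} proved it for the explicit parameters of tame non-singular supercuspidal representations, and Cotner and Feng \cite{CF} compare those parameters with the geometric ones. Gross and Reeder \cite{GR} and Reeder and Yu \cite{RY} predicted the formula $a=2b$ for simple and epipelagic supercuspidal representations. For simple supercuspidal representations in good characteristic, Heinloth, Ng\^o and Yun \cite{HNY} computed the adjoint conductor of the associated rigid local system. Our argument needs no rigidity, no transfer to ${\rm GL}_n$ and no description of $(K,\chi)$ or of $\varphi$. It applies, for example, to $E_8$ with $p=2$.

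Both theorems are deduced from the following one.

\begin{thm}\label{T:main3}
Let $(K,\chi)$ be a geometric character and $a$ an integer. Suppose that, for all $n$, every irreducible quotient of $\Pi_n$ has an inertially discrete parameter $\varphi$ with $a(\varphi)=a$. Then:
\begin{itemize}
\item[(i)] $a\le 2b$;
\item[(ii)] there is $c>0$ such that, for all sufficiently divisible $n$, the number of generic constituents of $\Pi_n$, counted with multiplicity, is at least $c\,q^{n(b-a/2)}$.
\end{itemize}
\end{thm}

The main point is (ii), which bounds the conductor from below. We impose $(K,\chi)$ at one point of $\mathbb P^1$ and Iwahori level at several others. The adjoint Hecke functor, integrated over the curve, then behaves like the tangent bundle of a symplectic space of local systems. Its rank $2e$ is given by the Grothendieck--Ogg--Shafarevich formula, so it involves $a$. In \S\ref{S:volume} we construct the corresponding volume form, as a class of degree $2e$ on the moduli of bundles. In \S\ref{S:regular} we show that this class is detected on the bundles with a regular unipotent automorphism. The cohomology of that locus is controlled by the Whittaker models of $\Pi_n$. Sections \ref{S:sheaves} and \ref{S:average} contain preparations, and Theorems \ref{T:main} and \ref{T:main2} are proved in \S\ref{S:proofs}.

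Several tools come from other work. Geometric supercuspidal data and the cleanness of their Hecke kernels are due to Sawin and Templier \cite{ST}. Averaging functors are due to Frenkel, Gaitsgory and Vilonen \cite{FGV}, and the device which makes them exact is that of Beilinson's basic lemma. The proof of Proposition \ref{P:exact} is close to arguments of Gaitsgory and of F\ae rgeman and Raskin \cite{FR}. The use of the derived Satake equivalence to produce Clifford relations is due to Liu and Wang \cite{LW} and Wang \cite{Wa}, for unramified forms.

\section{\bf Sheaves on the Moduli of Bundles}\label{S:sheaves}

Fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\C$. Let $B=TU$ be the standard Borel subgroup, $W$ the Weyl group, $r=\dim T$ and $N=\dim U$. Let $X=\mathbb P^1$, and let $v$ be a rational point with local field $F$.

\subsection{\bf Results on parameters.}\label{SS:param}
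We use the following facts, over each $\F_{q^n}$.
\begin{itemize}
\item[(a)] To a cuspidal automorphic representation one can attach a $\hG$-valued Galois representation $\tau$. It is unramified where the automorphic representation is, and is compatible with the Satake isomorphism there. At every place, its local semisimplification is the parameter of the local component \cite{La,GeL}.
\item[(b)] The map $\pi\mapsto\varphi_\pi$ is compatible with parabolic induction and with twisting by characters \cite{GeL}. In particular, $\pi$ is supercuspidal if $\varphi_\pi$ is inertially discrete.
\item[(c)] If $\pi$ has a nonzero vector fixed by the $m$-th congruence subgroup, then the slopes of $\varphi_\pi$ are bounded in terms of $m$ alone \cite[Th\'eor\`eme 8.1]{GeL}.
\item[(d)] The parameter $\varphi_\pi$ agrees with that of Fargues and Scholze \cite{LH}, so it depends neither on $\ell$ nor on the isomorphism $\Ql\cong\C$ \cite{Sc}. The category of smooth $\overline{\Z}_\ell$-representations decomposes according to the restriction of the parameter to wild inertia \cite{FS,DHKM}.
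\end{itemize}
Fact (d) is needed only for Theorem \ref{T:main2}.

\subsection{\bf Twisted sheaves.}\label{SS:twisted}
Call $(K,\chi)$ {\it cuspidal} if $\chi$ is nontrivial on the identity component of $K\cap g^{-1}(L^+R)g$, for every geometric point $g$ of $L^+G$ and every unipotent radical $R$ of a proper standard parabolic subgroup. By the Iwasawa decomposition and Mackey's formula, this holds if and only if all $\Pi_n$ are supercuspidal. Note here that if $\chi$ is trivial on the identity component of a subgroup, then $\chi_n$ is trivial on its rational points for sufficiently divisible $n$.

Let $\Sigma$ be a finite set of closed points of $X$, containing $v$ and at least one other rational point, and put $X^\circ=X-\Sigma$. At each point of $\Sigma$ we choose one of the following: a principal congruence subgroup, a geometric character, or the group $I$ with a multiplicative local system pulled back from $T$. {\it We always require one of the choices to be a cuspidal geometric character.} Let $Y$ be the moduli stack of $G$-bundles with these level structures. The local systems define a finite \'etale gerbe on $Y$. For a stack $\cB$ of finite type, possibly with a twisting of its own, $D(Y\times\cB)$ denotes the bounded derived category of mixed twisted complexes. Verdier duality $\DD$ inverts the twisting.

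An object $Q\in D(Y)$ has trace functions $Q_n$ over $\F_{q^n}$, and these are cusp forms of the given level. The bound in Harder's theorem on the support of cusp forms depends only on the degree of the level. So all twisted sheaves vanish outside the preimage of a fixed open substack of $\Bun_G$ of finite type. In particular, twisted perverse sheaves have finite length.

Let $\|Q_n\|$ be the $L^2$-norm, with a point $y$ weighted by $|\Aut(y)|^{-1}$. We use these standard consequences of the theory of weights (see \cite[Chapter 1]{Ka2}).
\begin{itemize}
\item A class in the Grothendieck group is determined by its trace functions.
\item If $Q$ is simple perverse of weight $0$, then $(\DD Q)_n=\overline{Q_n}$.
\item Geometrically simple, geometrically distinct perverse sheaves of weight $0$ have asymptotically orthonormal trace functions. So, if $w$ is the largest weight which occurs in a nonzero class $Q$, then $\limsup q^{-nw/2}\|Q_n\|$ is finite and nonzero.
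\end{itemize}

\subsection{\bf Hecke stacks.}
Let ${\bf p}:\Hk_h\to Y\times Y\times X^h$ classify two points of $Y$, $h$ points of $X$ (the legs), and an isomorphism of the underlying bundles away from $\Sigma$ and the legs. Twisted complexes with bounded support on these stacks have a convolution product $*$, defined by $!$-pushforward. Its unit $\one$ is the constant sheaf on the closed substack $Y\times X^h$. The functor ${\bf p}_!$ takes $*$ to the composition of kernels on $Y\times Y$, which we also write as $*$. Let $\Delta={\bf p}_!\one$ be the unit kernel.

Let $V$ be a tensor power of $\hg$. It gives a Satake sheaf $S_V$ on the part of $\Hk_1$ where the leg lies in $X^\circ$ and the isomorphism respects the level structures. We normalize $S_V$ to be perverse of weight $0$ on each affine Grassmannian. The resulting Hecke functor
\[ H_V:D(Y\times\cB)\longrightarrow D(Y\times\cB\times X^\circ) \]
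takes values in complexes which are universally locally acyclic over $X^\circ$. It commutes with duality relative to $X^\circ$ and with the sheaf operations in $\cB$, and its fibres $H_{V,x}$ are self-adjoint. Fusion gives the usual commutativity isomorphisms.

The next lemma is a geometric form of the product formula argument of \cite[\S2]{GaL}.

\begin{lemma}\label{L:embed}
Add a full level structure along a divisor $D$ disjoint from $v$, giving a stack $Y^D$. Consider modifications at $v$ and at legs in $X-D$, with a given bound on the poles, which respect the level structures away from $v$. Over a given open substack of finite type of $\Bun_G\times\Bun_G$, their moduli stack is a closed substack of $Y^D\times Y^D\times(X-D)^h$ as soon as $\deg D$ is large.
\end{lemma}

\begin{proof}
Embed $G$ in a special linear group. The modifications then form a closed subscheme of the linear scheme of homomorphisms of vector bundles with bounded poles. If $\deg D$ is large, restriction to $D$ is injective on every fibre of this linear scheme, and so is a closed embedding. The level structures prescribe the restriction to $D$.
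\end{proof}

\subsection{\bf The diagonal.}
The following statement is of the same kind as the cleanness theorem of \cite{ST}. We give a proof in the generality that we need.

\begin{prop}\label{P:diag}
The map ${\bf p}_!\one\to{\bf p}_*\one$ is an isomorphism, and $\Delta[\dim Y]$ is perverse.
\end{prop}

\begin{proof}
Let $\overline G$ be the wonderful compactification \cite[\S6.1]{BK}. Embed it equivariantly in $\mathbb P(\mathcal V)$ by a very ample divisor whose support is the boundary. There is an invariant linear form $\sigma_0$ on $\mathcal V$, and $G$ is the locus $\sigma_0=1$ in the cone over $\overline G$. Given bundles $\mathcal E,\mathcal E'$, consider the nonzero global sections $\sigma$ of the associated bundle of cones, up to scalars. They form a stack which is projective over $Y\times Y$. The function $\sigma_0(\sigma)$ is constant on $X$, and it is nonzero exactly when $\sigma$ comes from an isomorphism of bundles. Let $j$ be the inclusion of this open part, which contains $Y$ as a closed substack. We show that $j_*\one$ vanishes on the boundary.

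Take a boundary point $(y,y',\sigma)$ over a large finite field. Let $k$ be the function field of $X$ over that field, with adeles $\A$. At the generic point of $X$, the section $\sigma$ lies in a boundary orbit of $\overline G$. So it defines a proper parabolic reduction of $\mathcal E'_k$, whose unipotent radical $R$ fixes $\sigma$. Choose a rational point $z\in X^\circ$ at which $\sigma\ne0$.

Pass to the pro-smooth cover on which both bundles are trivialized on the formal disc at $z$, and then to the open set on which $\sigma(z)$ lies in the big cell. There $\sigma$ is, on the disc, a unit multiple of $u_1\,{\bf t}\,u_2$. Here $u_1$ and $u_2$ lie in opposite maximal unipotent subgroups, and ${\bf t}$ lies in the partial compactification $\A^r$ of $T$. For a root $\alpha$ which is regular on $\A^r$, and for $f\in k_z$, the pair
\[ \big(u_1\,x_\alpha(\alpha({\bf t})f)\,u_1^{-1},\ u_2^{-1}\,x_\alpha(f)\,u_2\big) \]
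fixes $\sigma$. Regluing the bundles by this pair is an automorphism of our open set. It preserves the boundary and the sheaf $\one$, hence also $j_*\one$. At the given point, $\alpha({\bf t})=0$ for the roots of $R$. So the stalks of $j_*\one$ do not change when $y'$ is reglued by $R(k_z)$.

Let $\phi$ be the trace function of one cohomology sheaf of $j_*\one$, and represent $y'$ by $g'\in G(\A)$. The function $x\mapsto\phi(y,xg',\sigma)$ on $R(k)\backslash R(\A)$ is locally constant and invariant under $R(k_z)$. It is constant, by strong approximation. But it transforms by a nontrivial character under a subgroup of $R(\A)$, because one of the level structures is cuspidal. So it is zero. This holds over all finite extensions, and so the stalk vanishes.

The last assertion follows because the diagonal of $Y$ is affine.
\end{proof}

\begin{prop}\label{P:exact}
The functor $H_V[1]$ is exact for the perverse t-structures.
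\end{prop}

\begin{proof}
By local acyclicity it is enough to treat $H=H_{V,x}$. Since $H$ commutes with duality, Proposition \ref{P:diag} gives ${\bf p}_!S_V\cong{\bf p}_*S_V$ over $x$. The map ${\bf p}$ is affine on the support, so this kernel is perverse after the shift $[\dim Y]$. All these kernels live on one stack of finite type. Hence, for fixed $\cB$, the perverse amplitude of $H_{V,x}$ is bounded above independently of $V$.

Let $i$ be maximal with ${}^p\mathcal H^i(HQ)\ne0$ for some simple $Q$, and suppose that $i>0$. Let $Q'$ be a simple quotient of ${}^p\mathcal H^i(HQ)$. By the hard Lefschetz theorem there is, geometrically, a nonzero map $Q'[i]\to HQ$. By adjunction, $Q$ is a quotient of ${}^p\mathcal H^i(HQ')$. The functor ${}^p\mathcal H^i\circ H$ is right exact, so $H^{2j}Q$ has cohomology in degree $2ji$ for all $j$. Since $H^{2j}=H_{V^{\otimes2j},x}$, this contradicts the bound. So $H$ is right exact, and by duality it is exact.
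\end{proof}

\section{\bf Averaging Functors and Conductors}\label{S:average}

\subsection{\bf Averaging functors.}
Let $\cL$ be a local system on $X^\circ$ with finite monodromy, all of whose slopes at the points of $\Sigma-\{v\}$ exceed the bound of \S\ref{SS:param}(c). Every Galois representation of $F$ with finite image is the restriction of such an $\cL$: take its Katz--Gabber extension \cite{Ka1} and twist by an Artin--Schreier sheaf. Let $j$ be the inclusion of the complement of one closed point of $X^\circ$, and put
\[ \cS=Rj_*j^*\cL[1],\qquad A(Q)=\pr_!(\cS\otimes H_VQ), \]
where $\pr$ is the projection along $X^\circ$. Let $A^\dagger$ be the same functor with $\cL^\vee$ in place of $\cL$. The right adjoint of $A$ is
\begin{equation}\label{E:adj}
\DD A\DD:\ Q\mapsto\pr_*(\DD\cS\otimes H_VQ).
\end{equation}

\begin{lemma}
The functor $A$ is exact.
\end{lemma}

\begin{proof}
Let $Q$ be perverse. Then $P=\cS\otimes H_VQ$ is perverse, and $P=Rj_*j^*P$. As $X^\circ$ is an affine curve, $\pr_!P$ lies in degrees $0$ and $1$. Cohomology in degree $1$ would give a nonzero quotient $P'=\pr^*Q'[1]$ of $P$. Since $Rj_*$ is exact, the map $P'\to Rj_*j^*P'$ would then be surjective, which it is not.
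\end{proof}

The symmetric group acts on $A^h$, so we have exact functors $\wedge^hA$. As in \cite{FGV}, $\wedge^hA$ acts on trace functions by a Hecke operator. Its eigenvalue on the cusp forms with parameter $\tau$ is the trace of Frobenius on $\wedge^h\mathcal H_\tau$, where $\mathcal H_\tau=H^0_c(X^\circ_{\overline\F_q},\cS\otimes V_\tau)$. The functor $\wedge^hA^\dagger$ gives the adjoint operator, which is also the complex conjugate one. Let $\nu$ denote the multiplicity of the trivial representation in the semisimplification of a representation of $I_F$, and put
\[ {\rm ht}(\tau)=\big(\Sw_v(\cL\otimes V_\tau),\,-\nu(\cL\otimes V_\tau)\big)\in\Z^2 . \]
We order $\Z^2$ lexicographically. For $\tau$ over $\F_{q^n}$, the Grothendieck--Ogg--Shafarevich formula and Poincar\'e duality give
\begin{equation}\label{E:det}
\dim\mathcal H_\tau=c_1+\Sw_v(\cL\otimes V_\tau),\qquad
|\det({\rm Frob}\,|\,\mathcal H_\tau)|^2=q^{n(c_2+\dim\mathcal H_\tau-\nu(\cL\otimes V_\tau))},
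\end{equation}
where $c_1$ and $c_2$ do not depend on $\tau$ or $n$.

\subsection{\bf Cleanness at $v$.}

\begin{prop}\label{P:clean}
Suppose that the level at $v$ is a geometric character as in Theorem \ref{T:main3}.
\begin{itemize}
\item[(i)] For every $Q\in D(Y\times\cB)$, the $!$- and $*$-extensions of $H_{\hg}Q$ across $v$ agree.
\item[(ii)] The same holds for the sheaf $S_{\hg}$ on $\Hk_1$.
\end{itemize}
\end{prop}

\begin{proof}
(i) We may assume that $Q$ is perverse. Take $V=\hg$, and take $\cL$ of rank one and unramified at $v$. By hypothesis, $h=\dim\mathcal H_\tau$ is constant and $\nu=0$. So the exact functor $\wedge^{h+1}A$ is zero on the Grothendieck group, hence zero. Put $\Phi=\wedge^hA$. By (\ref{E:det}), $\Phi\Phi^\dagger$ and $\Phi^\dagger\Phi$ act on the Grothendieck group as a Tate twist. So $\Phi$ takes simple objects to simple objects. The same holds for its right adjoint $\DD\Phi\DD$. The unit and counit are nonzero on simple objects, so they are isomorphisms. Thus $\Phi$ is an equivalence of the category of perverse sheaves.

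Since $\wedge^{h+1}A=0$, the Schur functors of $A$ define an action of the polynomial representations of ${\rm GL}_h$. Since the determinant acts invertibly, this action extends to all representations. Hence $\Phi^{-1}\circ\wedge^{h-1}A$ is right adjoint to $A$. Its eigenvalue at $\tau$ is the trace of Frobenius on $\mathcal H_\tau^\vee$. This space is $H^0_c(\DD\cS\otimes\hg_\tau)$, because there are no inertia invariants at any point of $\Sigma$. Comparing with (\ref{E:adj}), we find that
\[ \pr_*(\DD\cS\otimes H_{\hg}Q)\quad\text{and}\quad\pr_!(\DD\cS\otimes H_{\hg}Q) \]
have the same class. The difference of the two classes is $\pm([\Psi]-[\Psi(-1)])$, where $\Psi$ is the sum over $\Sigma$ of the unipotent nearby cycles. As $\Psi$ is perverse, it is zero. This gives (i).

(ii) Apply (i) to the unit kernel on $Y^D\times Y^D$, with $\deg D$ large. By Lemma \ref{L:embed}, $H_{\hg}\Delta$ is then the image of a smooth pullback of $S_{\hg}$ under a closed embedding.
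\end{proof}

\subsection{\bf Simple sheaves and inertial types.}\label{SS:closed}
This subsection is used only in \S\ref{S:proofs}. The level at $v$ is now arbitrary. Fix a parameter $\varphi$ of $G(F)$, and let
\[ \fS_n=\{\text{irreducible $\pi'$ of $G(F_n)$}:\ \Ad\circ\varphi_{\pi'}|_{I_F}\cong\Ad\circ\varphi|_{I_F}\}. \]
Let $E_n$ be the projection onto the cusp forms whose component at $v$ lies in $\fS_n$. The invariant ${\rm ht}$ depends only on the local parameter at $v$.

\begin{lemma}\label{L:galois}
Suppose that ${\rm ht}(\varphi_{\pi'})\le{\rm ht}(\varphi)$ for all $\cL$ and for $V=\hg$ and $\hg\otimes\hg$. Then $\pi'\in\fS_n$. Moreover, $\fS_n$ is cut out by the equalities ${\rm ht}(\varphi_{\pi'})={\rm ht}(\varphi)$ for finitely many pairs $(\cL,V)$, independent of $n$.
\end{lemma}

\begin{proof}
Choose a finite Galois group $\Gamma$ over $F$ such that both parameters, restricted to $I_F$, factor through its inertia subgroup. If $\cL$ is the regular representation of $\Gamma$, the two values of ${\rm ht}$ are equal, since they depend only on $\dim V$. By additivity, they are then equal for each irreducible representation of $\Gamma$. Let $\xi$ and $\xi'$ be the characters of inertia on $\hg$ under $\varphi$ and $\varphi_{\pi'}$. The equalities for $\nu$ say that the averages of $\xi'$ and $\xi'^2$ under conjugation by $\Gamma$ are $\xi$ and $\xi^2$. These characters are real, so $\xi'=\xi$.

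For the last assertion, choose $\Gamma$ for $\varphi$ alone and use its irreducible representations. The equalities for $\nu$ force $\Ad\circ\varphi_{\pi'}|_{I_F}$ to factor through $\Gamma$, and we conclude as before.
\end{proof}

\begin{prop}\label{P:closed}
(i) There is a product $c(z)$ of polynomials $1-z^i$ such that the operators $c(q^{-n})E_n$ are induced by an endomorphism of the Grothendieck group of $D(Y)$.

(ii) Let $Q\in D(Y)$ be simple perverse of weight $0$. Then either $\|E_nQ_n\|\to0$, or $E_nQ_n=Q_n$ for all $n$.
\end{prop}

\begin{proof}
(i) Fix $(\cL,V)$, and let $h$ be the largest value of $\dim\mathcal H_\tau$. By (\ref{E:det}), the eigenvalue of $\wedge^hA^\dagger\circ\wedge^hA$ is zero if $\dim\mathcal H_\tau<h$. Otherwise it is a power of $q^n$ which determines $\nu$. Polynomials in this operator give the corresponding projections, with denominators of the stated form. Now descend on $h$, and apply Lemma \ref{L:galois}.

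(ii) After extending $\F_q$, we may assume that $Q$ is geometrically simple; note that the $E_n$ are invariant under the Frobenius of $\F_q$. Fix $(\cL,V)$. Let ${\rm ht}(Q)$ be the maximum of ${\rm ht}(\tau)$ over the $\tau$ which occur in some $Q_n$. We claim that the part of $Q_n$ with ${\rm ht}(\tau)<{\rm ht}(Q)$ has norm tending to $0$. Granting this, if $\|E_nQ_n\|\not\to0$, then ${\rm ht}(Q)={\rm ht}(\varphi)$ for every $(\cL,V)$, and Lemma \ref{L:galois} finishes the proof.

Let $h$ be the value of $\dim\mathcal H_\tau$ when ${\rm ht}(\tau)={\rm ht}(Q)$. Let $\Phi$ be the twist of $\wedge^hA$ whose eigenvalues at these $\tau$ have absolute value $1$, and put $\Theta=\Phi^\dagger\Phi$. At the other $\tau$ which occur in $Q_n$, the eigenvalue of $\Theta$ is $0$ or $q^{-ni}$, with $1\le i\le i_0$. So the class of $Q$ is killed by $\Theta\prod_{i=0}^{i_0}(\Theta-q^{-i})$, where $q$ stands for the Tate twist. It follows that the geometric length of $\Theta^jQ$ is a polynomial in $j$ for $j\ge1$.

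Let $w_j$ be the top weight of $\Phi^jQ$. Looking at norms, we see that the $w_j$ are at most $0$ and non-increasing. They are bounded below, by the top weight of the nonzero class which (i) attaches to the part of $Q$ with ${\rm ht}(\tau)={\rm ht}(Q)$. So $w_j=w$ for all large $j$. Let $Q'$ be a simple quotient of $\Phi^jQ$ of weight $w$. By adjunction, $\DD Q$ is a quotient of $\Phi^j\DD Q'$. Taking complex conjugates of trace functions, we see that a twist of $Q$ of weight $2w$ is a constituent of $\Phi^{\dagger j}Q'$, and hence of $\Theta^jQ$.

Suppose that $w<0$. Then $\Theta^{2j}Q$ contains twists of $Q$ of weights $2w$ and $4w$. By exactness, the length of $\Theta^{2ji}Q$ is at least $2^i$, which is a contradiction. So $w=0$. Hence $\Theta^jQ$ has weights at most $0$ and contains a twist of $Q$ of weight $0$. Since $\Theta$ does not increase norms, there is no other constituent of weight $0$. Therefore $\|(\Theta^jQ)_n\|\to1$. As $\|Q_n\|\to1$ and the eigenvalues other than $1$ tend to $0$, the claim follows.
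\end{proof}

\section{\bf The Volume Class}\label{S:volume}

In this section and the next, $(K,\chi)$ is as in Theorem \ref{T:main3}, with $L^mG\subset K$. We are free to enlarge $\F_q$. Take
\[ \Sigma=\{v,w_1,\dots,w_s\},\qquad s\ge m+1, \]
with the $w_i$ rational. The level is $(K,\chi)$ at $v$, and $(I,\theta)$ at each $w_i$, where $\theta$ is a sufficiently general multiplicative local system on $T$. The integer $a$ is even by \cite{Se}. We put
\begin{equation}\label{E:de}
d=\dim Y=b+sN-\dim G,\qquad e=a/2+sN-\dim G .
\end{equation}
We have $D(Y)\ne0$, since the trivial bundle with opposite flags at $v$ and $w_1$ has no automorphisms. We write $S=S_{\hg}$ and $\hT$ for the Cartan subalgebra of $\hg$, and we ignore Tate twists.

\subsection{\bf The class $\kappa$.}
The derived Satake equivalence \cite{BF} provides a morphism
\[ \kappa:\one\longrightarrow S[2] \]
over $X^\circ$, which corresponds to the inclusion of $\hg$ in its enveloping algebra. It has two properties that we need.
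\begin{itemize}
\item[($\kappa1$)] Its $T$-equivariant hyperbolic restriction at the base point of the affine Grassmannian is a nondegenerate element of $\hT\otimes H^2(BT)$. Indeed, hyperbolic restriction corresponds to restriction from $\hg^*$ to $\hT^*$ \cite{GiR}.
\item[($\kappa2$)] Let $\beta$ be the commutativity isomorphism and $[\delta]$ the class of the diagonal of $X^\circ\times X^\circ$. Then
\[ \beta\circ(S*\kappa)-\kappa*S=[\delta]\cdot\mu, \]
where $\mu:\hg\to\hg\otimes\hg$ is a nonzero multiple of the transpose of the bracket.
\end{itemize}
To see ($\kappa2$), note that the left side vanishes off the diagonal. So it is $[\delta]\cdot\mu$ for some morphism $\mu$ of representations. Restrict to the diagonal, equivariantly for loop rotation. The left side becomes the difference between the left and right actions of $\hg$ on a free Harish-Chandra bimodule, which is $\hbar$ times the adjoint action. See \cite[\S2]{Wa} for this computation.

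\subsection{\bf The points $w_i$.}

\begin{lemma}\label{L:w}
The unipotent nearby cycles of $S$ at $w_i$ are $\hT\otimes\one$, with trivial monodromy. The map $\one\to\hT\otimes\one[2]$ induced by $\kappa$ is the pullback $x_i\in\hT\otimes H^2(Y)$ of the element in ($\kappa1$), under the $T$-torsor at $w_i$.
\end{lemma}

\begin{proof}
We compute on the usual local model: the family over $\A^1$ which degenerates ${\rm Gr}_G\times G/U$ to $LG/I^+$. The nearby cycles are $(I,\theta)$-equivariant on both sides. They live on a finite set of double cosets, independent of $\theta$. If $\theta$ has trivial stabilizer in $W$, only translations $t^\lambda$ can occur. The family is equivariant for loop rotation, so the monodromy of the nearby cycles is inverse to that of loop rotation (see \cite[\S5.2]{AB}). On the double coset of $t^\lambda$, the latter has the eigenvalue given by $\lambda^*\theta$. For general $\theta$ this is nontrivial unless $\lambda=0$. So the unipotent part is supported on the unit section.

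This part is therefore equal to its hyperbolic restriction to the unit section, for the conjugation action of a regular cocharacter. Hyperbolic restriction commutes with nearby cycles \cite{Ri}. On the general fibre it gives the zero weight space $\hT$, as a constant sheaf. The same computation, done $T$-equivariantly, identifies the image of $\kappa$.
\end{proof}

Extend $S$ by zero across $v$. Let $S_!$ and $S_*$ be its $!$- and $*$-extensions across the $w_i$. By the lemma, the restriction of $S_*$ to $w_i$ is $\hT\otimes\one$ in each of the degrees $0$ and $1$. Let $S_{!*}$ be the truncation which keeps only degree $0$. By Proposition \ref{P:clean}(ii), $\kappa$ extends to a map $\one\to S_*[2]$ over $X$. The obstruction to lifting it to $S_{!*}$ comes from $H^1(BT)=0$. So we get
\begin{equation}\label{E:kappa}
\kappa:\one\longrightarrow S_{!*}[2]\quad\text{on }\Hk_1 .
\end{equation}

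Let $\sM_!$, $\sM$ and $\sM_*$ be the $!$-pushforwards of $S_![1]$, $S_{!*}[1]$ and $S_*[1]$ to $Y\times Y$. Then (\ref{E:kappa}) gives $\kappa:\Delta\to\sM[1]$.

Convolution with $S_{!*}$ involves only proper maps over $X-\{v\}$. So, for perverse $Q$, it yields the intermediate extension of $H_{\hg}Q[1]$ across the $w_i$, up to the shift. This is clean at $v$ by Proposition \ref{P:clean}(i), and $X-\{v\}$ is affine. Artin's theorem shows that convolution with $\sM$ is exact. The same holds on the other side, by duality. Thus, after the shift $[d]$, we have exact sequences of perverse sheaves
\[ 0\to\hT^{\,s}\otimes\Delta\to\sM_!\to\sM\to0,\qquad
0\to\sM\to\sM_*\to\hT^{\,s}\otimes\Delta\to0, \]
and all convolutions of these kernels are perverse. The commutativity isomorphisms of $\sM_!$ descend to $\sM$, since a leg in $X^\circ$ commutes with a leg near $w_i$. We use the Koszul sign rule throughout.

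\begin{lemma}\label{L:rank}
We have $\wedge^{2e+1}\sM=0$ and $\wedge^{2e}\sM\ne0$.
\end{lemma}

\begin{proof}
Each $\tau$ is tame at the $w_i$, by \S\ref{SS:param}(b). At $v$, the local system $\hg_\tau$ has no inertia invariants and has conductor $a$. So $H^*_c(X^\circ,\hg_\tau)$ lies in degree $1$ and has dimension $(s-2)\dim G+a=2e+sr$. As in \S\ref{S:average}, the last nonzero exterior power of $\sM_!$ has this degree. Now filter the exterior powers using the first exact sequence.
\end{proof}

\subsection{\bf The Pfaffian.}
By Proposition \ref{P:clean}(i), convolution with $\sM_*$ is the functor $\pr_*H_{\hg}[1]$, which is right adjoint to $\sM_!$. The natural map $\iota:\sM_!\to\sM_*$ is adjoint to a pairing $\omega:\sM_!*\sM_!\to\Delta$. Explicitly, one restricts to the diagonal, applies the Killing form and integrates over $X^\circ$. This pairing is alternating, and it factors through $\sM*\sM$. Let
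\[ \Pf:\sM^{2e}\longrightarrow\Delta \]
be the antisymmetrization of $\omega^{*e}$.

We claim that $\Pf\ne0$. The map $\wedge^{2e}\iota$ has image $\wedge^{2e}\sM\ne0$. So the pairing $\det\omega$ on $\wedge^{2e}\sM$, which is adjoint to it, is nonzero. Up to a nonzero constant, $\det\omega=\Pf*\Pf$. Indeed, this is a multilinear identity for an alternating form on a vector space of dimension $2e$, so it is a formal consequence of $\wedge^{2e+1}\sM=0$. The claim follows.

We now define the volume class
\[ u=\Pf\circ\kappa^{*2e}\in\Hom(\Delta,\Delta[2e]). \]
Let $Y_0$ be the moduli stack with level $K$ at $v$ only. Then $Y\to Y_0$ is a product of $s$ flag bundles. So $W^s$ acts on $H^*(Y)$, with invariants $H^*(Y_0)$. Let $\varpi$ be the $T$-torsor over $Y$ given by the flag at $w_1$.

\begin{prop}\label{P:volume}
\begin{itemize}
\item[(i)] The morphism $u$ is multiplication by a class in $H^{2e}(Y)$, which we also call $u$.
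\item[(ii)] It factors through the unit map $\Delta\to\Delta\otimes\varpi_*\Ql$.
\item[(iii)] The average $u_0\in H^{2e}(Y_0)$ of $u$ under $W^s$ has nonzero image in $\Hom(\Delta,\Delta[2e])$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Each term of $\Pf$ pairs off the $2e$ legs, and so defines a partial diagonal $X^e\subset X^{2e}$. Let $\mathcal C$ be the restriction of $S_{!*}^{*2e}$ to it. Over $(X^\circ)^e$, fusion and the Killing form give a map $\mathcal C\to\one$ on the Hecke stack. We check that it extends over $X^e$. Where a leg is at $v$, the complex $\mathcal C$ is zero. On a stratum where $i\ge1$ of the coordinates lie in $\{w_1,\dots,w_s\}$, it is a sum of Satake sheaves in the other legs, while the $!$-restriction of $\one$ is $\one[-2i]$. So the obstruction lies in an Ext group of negative degree between perverse sheaves, and it vanishes.

The extended map induces the given term of $\Pf$, because $\sM_!^{2e}\to\sM^{2e}$ is surjective. Composing it with the convolution power of (\ref{E:kappa}) gives a map $\one\to\one[4e]$ on the Hecke stack. This is a class in $H^{4e}(Y\times X^e)$. Integrating over $X^e$ and summing the terms, we obtain $u$.

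(ii) Define $\sM'$ like $\sM$, but with extension by zero at $w_1$. It is an extension of $\sM$ by $\hT\otimes\Delta$. By Lemma \ref{L:w}, the composite $\Delta\to\sM[1]\to\hT\otimes\Delta[2]$ is $x_1$. Let $\mathcal F$ be the fibre of $x_1:\Ql\to\hT[2]$, a complex pulled back from $BT$. We get a map
\[ \Delta\otimes\mathcal F\longrightarrow\sM'[1] \]
of objects with two-step filtrations. It is the identity on the subobject $\hT\otimes\Delta[1]$, and it is $\kappa$ on the quotient.

Put $h=2e+r$. Take the $h$-th convolution power in the filtered derived category, and pass to direct summands. This gives a filtered map
\[ \Delta\otimes{\rm Sym}^h\mathcal F\longrightarrow(\wedge^h\sM')[h]. \]
The graded pieces of the source are $\wedge^i\hT\otimes\Delta[i]$, for $0\le i\le r$, and the one with $i=r$ is a subobject. By Lemma \ref{L:rank}, the only nonzero graded piece of the target is $\wedge^r\hT\otimes\wedge^{2e}\sM[h]$. So the restriction of the map to that subobject is the associated graded map, which is a nonzero multiple of the antisymmetrization of $\kappa^{*2e}$. Finally, ${\rm Sym}^h\mathcal F[-r]$ is the Koszul complex on a basis of $H^2(BT)$, by ($\kappa1$). It is therefore $\varpi_*\Ql$, and the subobject is given by the unit map. Composing with $\Pf$ proves (ii).

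(iii) Let $\mathbf S=S*\dots*S$, with $2e$ legs in $X^\circ$. Let $\mathsf P$ be a power of $\sM$. For a map of kernels $\phi:\Delta\to\mathsf P[i]$, form the composite
\[ \mathbf S\longrightarrow\mathbf S*\mathbf S\xrightarrow{\ \mathbf S*\phi*\mathbf S\ }\mathbf S*\mathsf P*\mathbf S[i]\cong\mathsf P*\mathbf S*\mathbf S[i]\longrightarrow\mathsf P[i] \]
of kernels over $(X^\circ)^{2e}$. The first arrow is $\mu$ in each leg, and the last is the Killing form in each leg. Integrating over the legs gives
\[ \partial\phi\in\Hom(\sM_!^{2e},\mathsf P[i-2e]). \]

We compute $\partial(\kappa^{*2e})$. As $\sM^{2e}$ injects into $\sM_*^{2e}$, we may keep the legs of the factors $\kappa$ in $X^\circ$. Use ($\kappa2$) to move each $\kappa$ to the left of $\mathbf S$. In each resulting term, a given $\kappa$ either passes all of $\mathbf S$, or is replaced by $[\delta]\cdot\mu$ at one leg of $\mathbf S$. If some leg of $\mathbf S$ is not used in this way, the term contains the composite $\hg\to\hg\otimes\hg\to\Ql$, which is zero. There are $2e$ legs and $2e$ factors $\kappa$, so in the other terms each leg is used exactly once. Such a leg contributes $[\delta]$ times a nonzero multiple of the Casimir operator of $\hg$. After integration, this is a nonzero multiple of $\iota$. Hence $\partial(\kappa^{*2e})$ is a nonzero multiple of the projection $\sM_!^{2e}\to\sM^{2e}$ followed by antisymmetrization. It follows that $\partial u$ is a nonzero multiple of $\Pf$, and so $\partial u\ne0$.

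Now $u-u_0$ is a sum of products $x\cdot u'$, where $x$ is a Chern class of the $T$-torsor at some $w_i$, and $u'\in H^{2e-2}(Y)$. Modifications in $X^\circ$ do not change these torsors, so $\partial(xu')=x\cdot\partial u'$. But $\partial u'$ lies in $\Hom(\sM_!^{2e},\Delta[-2])$, which is zero by perversity. So $\partial u_0=\partial u\ne0$.
\end{proof}

\section{\bf Proof of Theorem \ref{T:main3}}\label{S:regular}

In this section, cohomology is taken over $\overline\F_q$, and over a large open substack of $\Bun_G$ of finite type.

\subsection{\bf The inertia stack.}
Let $\cY$ be the stack of pairs $(y,\gamma)$ with $y\in Y$ and $\gamma\in\Aut(y)$. In a faithful representation, the characteristic polynomial of $\gamma$ is constant on $X$. Since $\gamma_v\in K$, the automorphism $\gamma$ is unipotent at every point. So $\theta$ pulls back trivially to $\cY$. We write $\chi$ for the pullback of $\chi$ under $\gamma\mapsto\gamma_v$. For a complex $\mathcal F$ on $Y$, Proposition \ref{P:diag} and Verdier duality give
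\begin{equation}\label{E:dual}
\Hom(\Delta\otimes\mathcal F,\Delta[i])=H^{2d-i}_c(\cY,\chi\otimes\mathcal F)^\vee .
\end{equation}
A class in $H^i(Y)$ corresponds to the following functional: restrict to $\gamma=1$, multiply by the class, and integrate over $Y$.

By Proposition \ref{P:volume}(iii), $H_c^{2(d-e)}(\cY,\chi)\ne0$. On the other hand, each $\Aut(y)$ is unipotent, so $H_c^*(\Aut(y),\chi)$ lies in degree $2\dim\Aut(y)$. Taking the compactly supported cohomology of $B\Aut(y)$ shifts degrees back by the same amount. Stratifying $Y$ by gerbes, we see that $H^*_c(\cY,\chi)$ vanishes in negative degrees. Thus $e\le d$. By (\ref{E:de}), this is Theorem \ref{T:main3}(i).

\subsection{\bf Passing to regular automorphisms.}
Let $U^{\rm reg}\subset U$ be the open set on which all simple root coordinates are nonzero. For $g_0\in U^{\rm reg}(\overline\F_q)$, let $Z(g_0)$ classify a point of $Y_0$, a trivialization of its fibre at $w_1$, and an automorphism $\gamma$ of the point of $Y_0$ such that
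\[ \gamma(w_1)=g_0,\qquad\gamma(w_2)=\dots=\gamma(w_s)=1. \]

\begin{lemma}\label{L:lower}
For some $g_0$ and some $i\ge2(d-e)+r-2N(s-1)$, we have $H^i_c(Z(g_0),\chi)\ne0$.
\end{lemma}

\begin{proof}
Let $\cY_0$ be the stack of pairs $(y,\gamma)$ with $y\in Y_0$ and $\gamma(w_i)=1$ for all $i$. The locus in $\cY$ where all $\gamma(w_i)=1$ is a product of flag bundles over $\cY_0$. The functional attached to $u_0$ factors through restriction to this locus and integration over the flags. So, by Proposition \ref{P:volume}(iii), there is a class
\[ \eta\in H_c^{2(d-e)-2sN}(\cY_0,\chi)\quad\text{with}\quad\int_{Y_0}u_0\cdot\eta\ne0 . \]

Pull $\eta$ back to the flag bundles. Then multiply it, for each $i$, by the pullback of the fundamental class of $\{1\}$ in $[U/B]$ under $\gamma\mapsto\gamma(w_i)$. We obtain $\eta'\in H_c^{2(d-e)}(\cY,\chi)$. On $\gamma=1$, each fundamental class becomes the product of the positive roots. The formula for integration over a flag bundle gives
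\[ \int_Yu\cdot\eta'=\pm|W|^s\int_{Y_0}u_0\cdot\eta\ne0 . \]
By Proposition \ref{P:volume}(ii) and (\ref{E:dual}), the image of $\eta'$ in $H^*_c(\cY,\chi\otimes\varpi_*\Ql)$ is nonzero.

We may perform the operations at $w_1$ first. Let $\cY_1$ be the stack on which $\gamma$ preserves a flag at $w_1$ and $\gamma(w_i)=1$ for $i\ge2$. Then $\eta$ has nonzero image in
\[ H_c^{2(d-e)-2N(s-1)}(\cY_1,\chi\otimes\varpi_*\Ql). \]
This image is obtained from the morphism $\Ql{}_{\{1\}}\to\varpi_*\Ql[2N]$ on $[U/B]$, where now $\varpi:[U/U]\to[U/B]$. The restriction of this morphism to the complement $U^{\rm irr}$ of $U^{\rm reg}$ is an element of
\[ H^{2N}_{\{1\}}([U^{\rm irr}/U])=H^{2N}_{\{1\}}(U^{\rm irr}). \]
This group is zero, because $\dim U^{\rm irr}=N-1$. So our nonzero class comes from the open part of $\cY_1$ where $\gamma(w_1)$ is regular.

Since $\varpi_*\Ql\cong\varpi_!\Ql[r]$, the $T$-torsor over this open part has nonzero $H_c$ in degree $2(d-e)+r-2N(s-1)$. It maps to the stack $[U^{\rm reg}/U]$, which has dimension $0$, and the fibres are the $Z(g_0)$. The lemma follows.
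\end{proof}

\subsection{\bf Whittaker models.}
Put $U_m=U(\mathcal O/t^m)$, viewed as an algebraic group of dimension $Nm$. Let $U_m\to\mathfrak a=(\mathcal O/t^m)^r$ be the homomorphism given by the simple root coordinates. Each linear form $\xi=(\xi_\alpha)$ on $\mathfrak a$ gives an Artin--Schreier sheaf $\psi_\xi$ on $U_m$. Call $\xi$ {\it generic} if all $\xi_\alpha\ne0$. For $g\in L^+G/K$, let $U_g\subset U_m$ be its stabilizer. It carries the conjugate $\chi^g$ of $\chi$. Consider the constructible sets
\[ R(\xi,i)=\{g:\ \dim U_g=i,\ \text{and $\chi^g\otimes\psi_\xi$ is trivial on $U_g^\circ$}\}. \]
They are unions of $U_m$-orbits of dimension $Nm-i$. Let $f$ be the maximum of $\dim R(\xi,i)-(Nm-i)$ over all $i$ and all generic $\xi$, with $f=-\infty$ if all these sets are empty.

\begin{lemma}\label{L:upper}
We have $H^i_c(Z(g_0),\chi)=0$ for $i>2f+r-2N(s-1)$.
\end{lemma}

\begin{proof}
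Stratify by the isomorphism class of the bundle, which is given by a dominant coweight $\lambda$. It is enough to treat one stratum $Z_\lambda$. The automorphism group of the bundle is the semidirect product of a constant Levi subgroup and the group $\Gamma$ of global sections of a twisted unipotent radical. Since $\gamma(w_2)=1$, we have $\gamma\in\Gamma$. Since $\gamma(w_1)$ is regular, $\lambda$ is regular, and the trivialization at $w_1$ is compatible with $B$. Thus $\Gamma=\prod_{\beta>0}H^0(X,\mathcal O(n_\beta))$, with $n_\beta=\langle\beta,\lambda\rangle$. Moreover,
\[ d_\alpha=n_\alpha-(s-1)\ge0\quad\text{for all simple }\alpha . \]

Let $\Gamma_0\subset\Gamma$ be the kernel of evaluation at $w_1$, of dimension $\sum_\beta n_\beta$. Let $\Omega\subset\Gamma$ be the set of $\gamma$ with the prescribed values at the $w_i$. Let $\cK$ be the complex on $L^+G/L^mG$ induced from $\chi$; its stalk at $x$ is the $H_c$ of the fixed locus of $x$ on $L^+G/K$, with coefficients in $\chi$. Then
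\[ R\Gamma_c(Z_\lambda,\chi)=R\Gamma_c(\Omega,\cK)[2\dim\Gamma_0], \]
where $\cK$ is pulled back by the jet of $\gamma$ at $v$.

If $\beta$ is not simple, then $n_\beta\ge2(s-1)$. So the sections of $\mathcal O(n_\beta)$ with prescribed values at the $w_i$ form an affine space of dimension $n_\beta+1-s\ge m$, and this space maps onto $\mathcal O/t^m$. This is the reason for taking $s$ large. Integrating over these coordinates therefore replaces $\cK$ by its pushforward $\overline\cK$ from $U_m$ to $\mathfrak a$, up to a shift. We get
\[ R\Gamma_c(Z_\lambda,\chi)=R\Gamma_c\Big(\prod_\alpha\Omega_\alpha,\ \overline\cK\Big)\Big[2\sum_\alpha d_\alpha+2N(s-1)+2(N-r)m\Big]. \]
Here $\Omega_\alpha=\gamma_\alpha+\Omega^0_\alpha$ is an affine space under $\Omega_\alpha^0=H^0(\mathcal O(n_\alpha)(-\sum_iw_i))$, which has dimension $d_\alpha$.

Let $\widehat\cK$ be the Fourier transform of $\overline\cK$, with stalks $\widehat\cK_\xi=R\Gamma_c(U_m,\cK\otimes\psi_\xi)$. Let $\Xi$ be the space of those $\xi$ for which each $\xi_\alpha$ kills $\Omega^0_\alpha$. Fourier inversion gives
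\begin{equation}\label{E:fourier}
R\Gamma_c(Z_\lambda,\chi)=R\Gamma_c\Big(\Xi,\ \widehat\cK\otimes\psi\big(-\textstyle\sum_\alpha\xi_\alpha(\gamma_\alpha)\big)\Big)[2N(s-1)+2Nm].
\end{equation}
We compute $\widehat\cK_\xi$ by projecting to $L^+G/K$. The fibre at $g$ contributes $R\Gamma_c(U_g,\chi^g\otimes\psi_\xi)$. If some $\xi_\alpha=0$, this vanishes, since $(K,\chi)$ is cuspidal. If $\xi$ is generic, we find that $\widehat\cK_\xi$ lies in degrees at most $2(f+Nm)$.

As $G$ is adjoint, $T(\mathcal O/t^m)=((\mathcal O/t^m)^\times)^r$. The orbits of this group on the $\xi$ are indexed by the conductors $c_\alpha$ of the $\xi_\alpha$, and the stabilizers are connected. So the cohomology sheaves of $\widehat\cK$ are constant on each orbit. Now $\Omega^0_\alpha$ maps isomorphically to $\mathcal O/t^{d_\alpha}$, and the span of $\Omega^0_\alpha$ and $\gamma_\alpha$ maps isomorphically to $\mathcal O/t^{d_\alpha+1}$. Hence a generic orbit meets $\Xi$ only if all $c_\alpha\ge d_\alpha+1$. The forms of conductor at most $d_\alpha+1$ which kill $\Omega^0_\alpha$ make up a line, and $\xi_\alpha(\gamma_\alpha)$ is a coordinate on it. If $c_\alpha>d_\alpha+1$, translation by this line preserves the orbit, and the orbit contributes nothing to (\ref{E:fourier}). The remaining orbit meets $\Xi$ in $\mathbb G_m^r$, and contributes a constant multiple of $R\Gamma_c(\mathbb G_m,\psi)^{\otimes r}$, which lies in degree $r$. So (\ref{E:fourier}) lies in degrees at most
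\[ 2(f+Nm)+r-2N(s-1)-2Nm. \qedhere \]
\end{proof}

\subsection{\bf End of the proof.}
Lemmas \ref{L:lower} and \ref{L:upper} give
\[ f\ge d-e=b-a/2 . \]
Choose a generic $\xi$ and an integer $i$ at which $f$ is attained. There is an irreducible variety, generically finite over a top-dimensional component of $R(\xi,i)$, over which the component groups of the $U_g$ and the local systems $\chi^g\otimes\psi_\xi$ become trivial. Let $n$ be sufficiently divisible. By the Lang--Weil estimate, there are then at least $c\,q^{n\dim R(\xi,i)}$ rational points $g$ such that the character $\chi^g\psi_\xi$ of $U_g(\F_{q^n})$ is trivial. They fall into at least $c\,q^{nf}$ orbits of $U_m(\F_{q^n})$.

Extend $\psi_\xi$ to a generic character of $U(F_n)$. Distinct orbits give distinct double cosets $U(F_n)gK_n$, and each of these supports a Whittaker functional on $\Pi_n$. By the uniqueness of Whittaker models, $\Pi_n$ has at least $c\,q^{nf}$ generic constituents. This proves Theorem \ref{T:main3}.

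\section{\bf Proofs of Theorems \ref{T:main} and \ref{T:main2}}\label{S:proofs}

Let $\varphi=\varphi_\pi$ be inertially discrete, and let $\fS_n$ be as in \S\ref{SS:closed}. Its members are supercuspidal, so it defines an idempotent in the Bernstein centre of $G(F_n)$. We also call this idempotent $E_n$.

\subsection{\bf From global to local.}
Put $\HH=I^+/L^mG$. Say that a class $J$ in the Grothendieck group of mixed complexes on $\HH$ is {\it of type $\varphi$} if $E_nJ_n=J_n$ for all $n$. Here $J_n$ is extended by zero to $G(F_n)$, which acts by right translation. These classes form a two-sided ideal under convolution. A geometric character is of type $\varphi$ if and only if all irreducible quotients of all $\Pi_n$ lie in $\fS_n$.

Take full level $m$ at $v$, an affine generic character of $I^+$ at a second rational point $v'$, and full level along a divisor $D$. The affine generic character is cuspidal, because every nonzero coweight is positive on the gradient of some simple affine root. So \S\ref{SS:closed} applies to the resulting stack $Y^D$. Regluing the trivial bundle at $v$ gives a map $i:LG/L^mG\to Y^D$. By Lemma \ref{L:embed}, if $\deg D$ is large, then $i$ embeds any given bounded closed subset as a closed substack of an open substack of $Y^D$.

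\begin{lemma}\label{L:local}
(i) Let $J$ be a simple perverse sheaf of weight $0$ on $\HH$ which is not of type $\varphi$. If $\deg D$ is large, then $\|E_n(i_!J)_n\|\to0$.

(ii) If a class is of type $\varphi$, then so are its simple constituents.
\end{lemma}

\begin{proof}
(i) The intermediate extension $Q$ of $J$ to $Y^D$ differs from $i_!J$ by terms of negative weight. Choose $n$ and $g$ such that $(E_nJ_n)(g)\ne J_n(g)$. On functions of level $m$, the idempotent $E_n$ acts by a compactly supported kernel. So this inequality involves only the values of $J_n$ on a bounded set. If $\deg D$ is large, $i^*Q$ agrees with $J$ on that set. Hence $E_nQ_n\ne Q_n$, and we apply Proposition \ref{P:closed}(ii).

(ii) Subtract the constituents of type $\varphi$. The remainder $J'$ is still of type $\varphi$, so $\|J'_n\|=\|E_n(i_!J')_n\|$. If $J'$ were nonzero, with top weight $w$, then by (i) this norm would be $o(q^{nw/2})$. That is impossible.
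\end{proof}

\subsection{\bf Proof of Theorem \ref{T:main}.}
The function $E_n\chi_n$ is supported on the elements which intertwine $\chi_n$. These lie in a bounded set, independent of $n$. Indeed, let $g=g_1t^\lambda g_2$ with $g_1,g_2\in L^+G$, $\lambda$ dominant and $\langle\alpha,\lambda\rangle\ge m$ for some simple root $\alpha$. Let $R$ be the unipotent radical of the corresponding maximal parabolic subgroup. Then $g$ conjugates $K\cap g_2^{-1}(L^+R)g_2$ into $L^mG$. Since $(K,\chi)$ is cuspidal, $g$ does not intertwine $\chi_n$.

Hence, for $\deg D$ large and for all $n$,
\[ \frac{\|E_n(i_!\chi)_n\|^2}{\|(i_!\chi)_n\|^2}=q^{-nb}\sum_{\pi'}d(\pi'), \]
where $\pi'$ runs over the constituents of $\Pi_n$ which lie in $\fS_n$, with multiplicity. By Proposition \ref{P:closed}(i), the left side times $c(q^{-n})$ has the form $\sum_jc_j\alpha_j^n$, with $\alpha_j\ne0$. It is nonzero for $n=1$, and so for infinitely many $n$. For those $n$, the right side is bounded below by a positive constant, by hypothesis. Lemma \ref{L:local}(i) now shows that $\chi$ is of type $\varphi$. This is part (i) of the theorem.

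So Theorem \ref{T:main3} applies, with $a=a(\varphi)$. It gives $a\le2b$ and part (iii). The length of $\Pi_n$ is bounded in $n$, by the hypothesis on formal degrees. So Theorem \ref{T:main3}(ii) also gives $2b\le a$. This proves Theorem \ref{T:main}.

\subsection{\bf Types on the pro-$p$ Iwahori subgroup.}
We turn to Theorem \ref{T:main2}.

\begin{lemma}\label{L:wild}
A parameter $\varphi'$ which agrees with an inertially discrete parameter $\varphi''$ on wild inertia is conjugate to it on $I_F$.
\end{lemma}

\begin{proof}
Let $\mathcal Z\subset\hG$ be the centralizer of the image of wild inertia. Since that image is a $p$-group, so is $\pi_0(\mathcal Z)$ \cite[Proposition A.4]{JMO}. Choose a lift, of order prime to $p$, of a generator of tame inertia, and let $g'$ and $g''$ be its images under the two parameters. Then $g'\in\mathcal Zg''$. By the Schur--Zassenhaus theorem, we may conjugate by $\mathcal Z$ so that $g'\in\mathcal Z^\circ g''$. The element $g''$ fixes no nonzero vector of ${\rm Lie}(\mathcal Z)$. By the Lang--Steinberg theorem, $\mathcal Z^\circ g''$ is a single conjugacy class under $\mathcal Z^\circ$.
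\end{proof}

\begin{lemma}\label{L:type}
If $m$ is large, then for infinitely many $n$ there is an irreducible representation $\rho_n$ of $\HH(\F_{q^n})$ such that $E_n$ is the identity on $\ind_{I^+}^{G(F_n)}\rho_n$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{GaL}, there is a cuspidal representation which is $\pi$ at $v$ and contains the affine generic character at $v'$. So $E_1\ne0$ on the cusp forms of some level. Proposition \ref{P:closed}(i) shows that $E_n\ne0$ at that level for infinitely many $n$. Thus there is $m_0$ such that, for these $n$, the set $\fS_n$ has members of depth at most $m_0$. Fix such an $n$, and let $\varepsilon$ be the Bernstein idempotent of the set of these members.

The idempotent $\varepsilon$ is integral at every prime other than $p$. This follows from Lemma \ref{L:wild}, from \S\ref{SS:param}(d), and from the decomposition by depth over $\Z[1/p]$ \cite{Da}. Let $G^0\subset G(F_n)$ be the subgroup generated by the parahoric subgroups. Our set is stable under twisting by the characters of $G(F_n)/G^0$, so $\varepsilon$ is supported on $G^0$.

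In this proof we give $I^+$ volume $1$. Let $\pi^0$ be an irreducible $G^0$-summand of a member of our set. The resolution of Schneider and Stuhler \cite{SS} gives
\[ d(\pi^0)=\sum_\sigma(-1)^{\dim\sigma}\,\frac{\dim(\pi^0)^{U_\sigma}}{[P_\sigma:I^+]} . \]
Here $\sigma$ runs over the faces of the standard chamber, $P_\sigma$ is the parahoric subgroup, and $U_\sigma\subset P_\sigma$ is a normal subgroup whose level depends only on $m_0$. Choose $m$, independent of $n$, so that all $U_\sigma$ contain $L^mG$.

Among the irreducible representations of the $p$-group $\HH(\F_{q^n})$ which occur in members of our set, let $\rho_n$ have the least dimension $p^\alpha$. The indices $[P_\sigma:I^+]$ are prime to $p$. So every $d(\pi^0)$ lies in $p^\alpha\Z_{(p)}$. Let $e_\rho$ be the primitive idempotent given by a character from which $\rho_n$ is induced. The number $(\varepsilon*e_\rho)(1)$ is the formal degree of $\varepsilon\cdot\ind_{I^+}^{G^0}\rho_n$. It is positive, it is at most $e_\rho(1)=p^\alpha$, it lies in $p^\alpha\Z_{(p)}$, and it is integral away from $p$. So it equals $p^\alpha$. Hence $\varepsilon*e_\rho=e_\rho$.
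\end{proof}

\subsection{\bf Proof of Theorem \ref{T:main2}.}
Take $m$ as in Lemma \ref{L:type}. We first show that some simple perverse sheaf on $\HH$ is of type $\varphi$. Suppose not. Let $J^{(0)}$ be the class of the skyscraper sheaf at $1$, and define classes $J^{(j)}$ by
\[ J^{(j+1)}_n=c(q^{-n})\cdot i^*E_n\,i_!J^{(j)}_n , \]
using Proposition \ref{P:closed}(i). At each step we choose $D$ so large that Lemma \ref{L:local}(i) applies to all constituents of $J^{(j)}$. Then the top weight drops by at least $1$ at each step. On the other hand, for $n$ as in Lemma \ref{L:type}, each step multiplies the $\rho_n$-isotypic component by $c(q^{-n})$, which tends to $1$. This component of $J_n^{(0)}$ has norm at least $q^{-n\dim\HH/2}$. So the top weights are at least $-\dim\HH$, a contradiction.

Next we use the character sheaves of Boyarchenko and Drinfeld \cite{BD,Bo} on the unipotent group $\HH$. We need three facts about the minimal idempotents $\mathbf e$ of the conjugation-equivariant derived category.
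\begin{itemize}
\item The trace functions of the $\mathbf e$ defined over $\F_{q^n}$ are orthogonal central idempotents whose sum is the unit.
\item The objects $\mathbf e*\mathcal F$ are built from finitely many simple perverse sheaves. Up to a shift, these generate a fusion category with unit $\mathbf e$.
\item Each $\mathbf e$ comes from a pair $(K,\chi)$, with $K$ connected. Over every field of definition of the pair, $\mathbf e$ acts as the identity on the representation induced from $\chi_n$.
\end{itemize}
Let $J$ be simple of type $\varphi$. Convolve it with its adjoint and average under conjugation. This gives a nonzero equivariant class $z$ of type $\varphi$. After enlarging $\F_q$, we have $\mathbf e*z\ne0$ for some $\mathbf e$. By Lemma \ref{L:local}(ii), one of the simple objects of the fusion category is of type $\varphi$. Its convolution with its dual contains $\mathbf e$, so $\mathbf e$ is of type $\varphi$ by the same lemma. Hence so is $\chi$. This proves (i).

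Finally, apply Theorem \ref{T:main3} to $(K,\chi)$. For sufficiently divisible $n$, the representation $\Pi_n$ has at least $c\,q^{n(b-a/2)}$ generic constituents, with $a=a(\varphi)$. Their formal degrees add up to at most $q^{nb}$. So one of them has formal degree at most $c^{-1}q^{na/2}$. This proves (ii), and completes the proof of Theorem \ref{T:main2}.

\begin{thebibliography}{DHKM}

\bibitem[AB]{AB} S. Arkhipov and R. Bezrukavnikov, {\it Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[BP]{BP} R. Beuzart-Plessis, {\it The Hiraga--Ichino--Ikeda conjecture on formal degrees for classical groups}, preprint (2025).

\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, {\it Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem[Bo]{Bo} M. Boyarchenko, {\it Character sheaves and characters of unipotent groups over finite fields}, Amer. J. Math. 135 (2013).

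\bibitem[BD]{BD} M. Boyarchenko and V. Drinfeld, {\it Character sheaves on unipotent groups in positive characteristic: foundations}, Selecta Math. 20 (2014).

\bibitem[BK]{BK} M. Brion and S. Kumar, {\it Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser (2005).

\bibitem[CF]{CF} S. Cotner and T. Feng, {\it Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

\bibitem[Da]{Da} J.-F. Dat, {\it Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, {\it Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

\bibitem[FR]{FR} J. F\ae rgeman and S. Raskin, {\it Non-vanishing of geometric Whittaker coefficients for reductive groups}, J. Amer. Math. Soc. (2025).

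\bibitem[FS]{FS} L. Fargues and P. Scholze, {\it Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory and K. Vilonen, {\it On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

\bibitem[GaL]{GaL} W. T. Gan and L. Lomel\'i, {\it Globalization of supercuspidal representations over function fields and applications}, J. Eur. Math. Soc. 20 (2018).

\bibitem[GeL]{GeL} A. Genestier and V. Lafforgue, {\it Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[GiR]{GiR} V. Ginzburg and S. Riche, {\it Differential operators on $G/U$ and the affine Grassmannian}, J. Inst. Math. Jussieu 14 (2015).

\bibitem[GR]{GR} B. Gross and M. Reeder, {\it Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).

\bibitem[HNY]{HNY} J. Heinloth, B. C. Ng\^o and Z. Yun, {\it Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013).

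\bibitem[HII]{HII} K. Hiraga, A. Ichino and T. Ikeda, {\it Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008); correction, ibid.

\bibitem[JMO]{JMO} S. Jackowski, J. McClure and B. Oliver, {\it Homotopy classification of self-maps of $BG$ via $G$-actions}, Ann. of Math. 135 (1992).

\bibitem[Ka1]{Ka1} N. Katz, {\it Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier 36 (1986).

\bibitem[Ka2]{Ka2} N. Katz, {\it Moments, monodromy, and perversity}, Ann. of Math. Stud. 159 (2005).

\bibitem[Kr]{Kr} Anantha Krishna B, {\it The formal degree conjecture for groups over local function fields}, arXiv:2605.26031.

\bibitem[La]{La} V. Lafforgue, {\it Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[LH]{LH} S. D. Li-Huerta, {\it Local-global compatibility over function fields}, arXiv:2301.09711.

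\bibitem[LW]{LW} S. Liu and Z. Wang, {\it Higher period integrals and derivatives of $L$-functions}, preprint (2025).

\bibitem[Oh]{Oh} K. Ohara, {\it On the formal degree conjecture for non-singular supercuspidal representations}, Int. Math. Res. Not. (2023).

\bibitem[RY]{RY} M. Reeder and J.-K. Yu, {\it Epipelagic representations and invariant theory}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Ri]{Ri} T. Richarz, {\it Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).

\bibitem[ST]{ST} W. Sawin and N. Templier, {\it On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. Amer. Math. Soc. 34 (2021).

\bibitem[SS]{SS} P. Schneider and U. Stuhler, {\it Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

\bibitem[Sc]{Sc} P. Scholze, {\it Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.

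\bibitem[Sch]{Sch} D. Schwein, {\it Formal degree of regular supercuspidals}, J. Eur. Math. Soc. 26 (2024).

\bibitem[Se]{Se} J.-P. Serre, {\it Conducteurs d'Artin des caract\`eres r\'eels}, Invent. Math. 14 (1971).

\bibitem[Ta]{Ta} Y. Takanashi, {\it On the Hiraga--Ichino--Ikeda conjecture on formal degrees for ${\rm G}_2$}, arXiv:2609.19430.

\bibitem[Wa]{Wa} Z. Wang, {\it Diagonal cycles on Shtukas and the adjoint $L$-function}, arXiv:2607.25237.

\end{thebibliography}

\end{document}
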